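\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Lop}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\IP}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Properly embedded solitons for the inverse mean curvature flow]{Classification of properly embedded homothetic solitons for the inverse mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

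\begin{abstract}
We classify the properly embedded homothetic solitons for the inverse mean curvature flow in $\R^{n+1}$, $n\geq2$, with no assumption on symmetry, topology, curvature, or asymptotics. Apart from round hyperspheres, they exist exactly when the soliton constant exceeds $1/n$. For each such constant, the distribution of area at infinity gives a bijection between the solitons and the finite measures on $\S^n$ whose upper $(n-1)$-density is infinite at every point of their support. The sets of asymptotic directions that occur are precisely the nonempty compact sets of zero $(n-1)$-dimensional measure. As a special case, we extend the infinite bottles of Drugan, Lee, and Wheeler: there is exactly one expander with any prescribed finite collection of cylindrical ends of arbitrary directions and radii.
\end{abstract}

\maketitle

\section{Main results}

Drugan, Lee, and Wheeler \cite{DLW} proved that a closed hypersurface which moves by homotheties under the inverse mean curvature flow is a round hypersphere. They also constructed \emph{infinite bottles}, which are rotational expanders joining two coaxial cylinders. Our main result (Theorem~\ref{main}) determines all properly embedded homothetic solitons of dimension $n\geq2$ and codimension one.

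The classifying invariant is a measure on $\S^n$. Take the area measure of a noncompact soliton inside a large ball, project it radially to the unit sphere, and normalize by a power of the radius. We show that these measures converge, and that the limit $\mu$ satisfies
\[
\limsup_{r\to0}\frac{\mu(D_r(\theta))}{r^{n-1}}=\infty\quad\text{for every }\theta\in\supp\mu,
\]
where $D_r(\theta)\subset\S^n$ is the open geodesic disk (Proposition~\ref{measure}). Conversely, for each soliton constant $C>1/n$, every nonzero finite measure with this property comes from a soliton (Theorem~\ref{existence}), and from only one (Theorem~\ref{uniqueness}). Uniqueness is the hardest part.

In the last section we apply the classification. We determine all possible sets of asymptotic directions (Corollary~\ref{directions}), and we obtain existence and uniqueness of bottles with any number of necks (Theorem~\ref{bottles}). In $\R^3$, the solitons with $k$ ends form a $3k$-parameter family, and those with one end are rotational (Corollary~\ref{R3}). In higher dimensions there are solitons diffeomorphic to $\R^n$ with no symmetry at all.

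\section{Homothetic solitons - history and related work}

For closed solitons, the rigidity theorem of \cite{DLW} was extended by Castro and Lerma \cite{CL}, who showed that in any codimension they are minimal submanifolds of hyperspheres. Restrictions on complete or proper solitons were studied by Gimeno and Palmer \cite{GP} and by Kim and Pyo \cite{KP2}. The elementary part (1) of Theorem~\ref{main} overlaps with that work and is included for completeness.

To our knowledge, the complete noncompact hypersurface solitons known so far all come from a reduction to an ordinary differential equation. Rotational examples were found by Huisken and Ilmanen \cite{HI1997} and in \cite{DLW}, and were analyzed further by Hui \cite{Hui} and Hsu \cite{Hsu}. Kim and Pyo \cite{KP1} treated birotational solitons. The closest earlier rigidity result is due to Drugan, Fong, and Lee \cite{DFL}: a complete immersed expander with one asymptotically cylindrical end, or with two such ends on a common axis, is rotationally symmetric. See \cite{CCF} for other speeds.

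We use the level set equation of Huisken and Ilmanen \cite{HI2001}, and Lemma~\ref{gradient} adapts their interior mean curvature estimate. R.~Moser \cite{M2007} showed that this equation is a limit of the $p$-Laplace equation as $p\to1$. From this viewpoint, Lemma~\ref{harnack} is the counterpart of the classical weak Harnack inequality (compare \cite{MRS}), and Lemma~\ref{potential} is the counterpart of the potential estimate of Kilpel\"ainen and Mal\'y \cite{KM}.

Uniqueness for $p$-Laplace equations with singular measure data was proved very recently by De Filippis, Kuusi, and Mingione \cite{DKM} and by Hara \cite{Hara}. Our Lemma~\ref{kato} shares its general scheme with their proofs: the ratio of two solutions has finite energy, and this energy is negligible at suitable ``record'' radii around almost every point of the measure. Their arguments need strict monotonicity of the operator, which is lost at $p=1$. In our setting the energy controls only the angle between the two gradients, and Lemmas~\ref{compactness} and~\ref{locality} serve to recover their lengths.

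\section{Definitions and the classification theorem}

Throughout, $n\geq2$, hypersurfaces are smooth, connected, and without boundary, and $B_r(x)$ is an open ball in $\R^{n+1}$. We write $D$ for the Euclidean gradient and $\nabla$ for the gradient on $\S^n$. The letter $c$ denotes positive constants that may change from line to line, and $\ell=\frac{n+1}{n}$ is the exponent in the Sobolev inequality $\|\psi\|_{L^\ell}\leq c\|D\psi\|_{L^1}$ on $\R^{n+1}$.

\begin{definition}[\textbf{Homothetic solitons}]
A hypersurface $\Sigma^n\subset\R^{n+1}$ with position vector $X$ is a homothetic soliton with constant $C\neq0$ if $-\IP{\triangle_\Sigma X}{X}=1/C$. We set $\lambda=1/C$. In terms of the unit normal $\mathbf N$ with $\IP{X}{\mathbf N}>0$ and $H=\dv_\Sigma\mathbf N$, the equation reads
\begin{equation}\label{soliton}
H\IP{X}{\mathbf N}=\lambda,\quad\text{or equivalently}\quad\triangle_\Sigma|X|^2=2(n-\lambda).
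\end{equation}
The asymptotic directions of $\Sigma$ are the limit points of $X/|X|$ as $|X|\to\infty$ on $\Sigma$.
\end{definition}

\begin{definition}[\textbf{Admissible measures}]
For a finite positive Borel measure $\mu$ on $\S^n$, let
\[
\M\mu(\theta)=\sup_{r>0}\,r^{1-n}\mu(D_r(\theta)).
\]
We call $\mu$ admissible if $\mu\neq0$ and $\M\mu=\infty$ at every point of $\supp\mu$.
\end{definition}

The support $K$ of an admissible measure satisfies $\Hm^{n-1}(K)=0$. Indeed, given $\Lambda>0$, every point of $K$ is the center of arbitrarily small disks with $\mu(D_r)>\Lambda r^{n-1}$, so Vitali's covering lemma gives $\Hm^{n-1}(K)\leq c\mu(\S^n)/\Lambda$. In particular, $\S^n\setminus K$ is connected and has full measure.

\begin{theorem}[\textbf{Classification of properly embedded solitons}]\label{main}
Consider the properly embedded homothetic solitons $\Sigma^n\subset\R^{n+1}$ with a given constant $C=1/\lambda$.
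\begin{enumerate}
\item If $C<1/n$, there are none. If $C=1/n$, they are the round hyperspheres centered at the origin.
\item If $C>1/n$, then for each of them the formula
\begin{equation}\label{area}
\int_{\S^n}\varphi\,d\mu_\Sigma=\lim_{R\to\infty}\frac{n-\lambda}{R^{n-\lambda}}\int_{\Sigma\cap B_R(0)}\varphi\Big(\frac{X}{|X|}\Big)\,d\Sigma,\qquad\varphi\in C^0(\S^n),
\end{equation}
defines a measure $\mu_\Sigma$, and $\Sigma\mapsto\mu_\Sigma$ is a bijection onto the set of admissible measures.
\item In case (2), the set of asymptotic directions of $\Sigma$ is $\supp\mu_\Sigma$, the soliton is a radial graph over $\S^n\setminus\supp\mu_\Sigma$, and, with $c=c(n,\lambda)$,
\[
c^{-1}\,\M\mu_\Sigma(X/|X|)\leq|X|^\lambda\leq c\,\M\mu_\Sigma(X/|X|)\quad\text{on }\Sigma.
\]
\end{enumerate}
\end{theorem}

The theorem is the combination of Propositions~\ref{graph} and~\ref{measure} with Theorems~\ref{existence} and~\ref{uniqueness}.

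\subsection{Radial graphs and hyperspheres}

For a smooth function $w$ with $Dw\neq0$, put $\nu=Dw/|Dw|$ and $\sigma=\dv\nu$. Then $\sigma=\kappa_1+\dots+\kappa_n$ is the mean curvature of the level sets. Suppose that $\sigma\geq|Dw|$, and that $y$ is a maximum point of $w$ on $\overline{B_r(x)}$. Then $y\in\partial B_r(x)$, and the ball touches the level set through $y$ from the inside. Hence
\begin{equation}\label{contact}
x=y-r\nu(y),\qquad\kappa_i(y)\leq\frac1r,\qquad|Dw(y)|\leq\sigma(y)\leq\frac nr.
\end{equation}

\begin{proposition}[\textbf{Solitons are radial graphs}]\label{graph}
A properly embedded soliton has the form $\Sigma=\{e^{u(\theta)}\theta:\theta\in\Omega\}$, where $\Omega\subset\S^n$ is open and $u$ is smooth, bounded below, and tends to $+\infty$ at $\partial\Omega$. Either $\lambda=n$ and $u$ is constant on $\Omega=\S^n$, or $0<\lambda<n$ and $\Omega\neq\S^n$.
\end{proposition}

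\begin{proof}
The complement of $\Sigma$ has two components, and $\mathbf N$ points into the same one everywhere. Since $\IP X{\mathbf N}>0$, a ray from the origin enters this component each time it meets $\Sigma$, so it meets $\Sigma$ at most once. Thus the radial projection is a diffeomorphism of $\Sigma$ onto an open set $\Omega$. The stated properties of $u$ hold because $\Sigma$ is closed in $\R^{n+1}$ and misses the origin.

On the open cone over $\Omega$, define $w(x)=\lambda(\log|x|-u(x/|x|))$. Its level sets are the dilates of $\Sigma$, and $x\cdot Dw=\lambda$. So, for either sign of $\lambda$, equation (\ref{soliton}) is equivalent to
\begin{equation}\label{levelset}
\dv\frac{Dw}{|Dw|}=|Dw|.
\end{equation}
Suppose $\lambda<0$. Then $w\to+\infty$ at each boundary point of the cone, including the origin. Fix $x$ in the cone, at distance $R$ from its boundary. The function $M(r)=\max_{\overline{B_r(x)}}w$ is locally Lipschitz on $(0,R)$ and tends to $\infty$ as $r\to R$. With $y$ as in (\ref{contact}), we have $M(r)-M(r-\tau)\leq w(y)-w(y-\tau\nu(y))$. Hence $M'(r)\leq n/r$ almost everywhere, a contradiction.

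If $\lambda\geq n$, then $|X|^2$ is superharmonic and attains its minimum, so it is constant and $\lambda=n$. If $0<\lambda<n$, then $|X|^2$ has no maximum, so $\Omega\neq\S^n$.
\end{proof}

\section{The area measure at infinity}

\subsection{Estimates for supersolutions}

In this subsection, constants depend only on $n$.

\begin{definition}[\textbf{Supersolutions}]
A supersolution is a continuous function $V:\R^{n+1}\to(0,\infty]$, not identically $\infty$, such that outside $S=\{V=\infty\}$ the function $w=-\log V$ is smooth and satisfies $Dw\neq0$ and $\sigma\geq|Dw|$.
\end{definition}

This class is invariant under $V\mapsto aV(x_0+r\,\cdot)$ for $a,r>0$. Outside $S$ we have
\begin{equation}\label{flux}
\dv(V\nu)=V(\sigma-|Dw|)\geq0.
\end{equation}
We will use the cutoff functions
\[
\chi_k(s)=\min\{(s+2k)_+/k,\,1\},\qquad T_{t,\epsilon}(s)=\min\{(s-t)_+/\epsilon,\,1\}.
\]
Both $\chi_k(w)$ and $T_{t,\epsilon}(V)$ are locally Lipschitz on $\R^{n+1}$. Near $S$, the first equals $0$ and the second equals $1$. The letter $\psi$ always denotes a nonnegative smooth function with compact support.

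\begin{lemma}[\textbf{Weak Harnack inequality}]\label{harnack}
For a supersolution $V$, we have $|S|=0$, $w\in W^{1,1}_\loc$, and $\dv\nu=\sigma\in L^1_\loc$ as distributions on $\R^{n+1}$. The distribution $m=\dv(V\nu)$ is a positive Radon measure. There is $q=q(n)>1$ such that, for all concentric balls $B_r\subset B_{2r}$ and all $t\in\R$,
\begin{gather}
\int_{B_r}|Dw|\leq\int_{B_r}\sigma\leq cr^n,\qquad\sup_{B_r}\,(w-t)_+\leq c\fint_{B_{2r}}(w-t)_+,\label{basic}\\
\Big(\fint_{B_r}V^q\Big)^{1/q}\leq c\inf_{B_r}V,\qquad m(B_r)\leq cr^n\inf_{B_r}V.\label{WH}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step A.} Integration by parts outside $S$ gives
\begin{equation}\label{parts}
\int\psi\chi_k(w)\sigma+\int\psi\chi_k'(w)|Dw|=-\int\chi_k(w)\,\nu\cdot D\psi.
\end{equation}
Letting $k\to\infty$, we get $\int_{B_r\setminus S}\sigma\leq cr^n$. The locally Lipschitz functions $\max\{w,-k\}$ therefore have gradients bounded in $L^1_\loc$, and they are uniformly bounded on some ball. By the Poincar\'e inequality they are bounded in $L^1_\loc$. Hence $|S|=0$ and $w\in W^{1,1}_\loc$. Since $\chi_k'\leq1/k$, the limit of (\ref{parts}) says that $\dv\nu=\sigma$ on $\R^{n+1}$.

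\textbf{Step B.} Let $F\geq0$ be bounded and Lipschitz on each half-line $(-\infty,t]$. Testing $\dv\nu\geq|Dw|$ with $\psi F(w)$ gives
\begin{equation}\label{cacc}
\int\psi\,\big(F(w)+F'(w)\big)|Dw|\leq\int F(w)|D\psi|.
\end{equation}
If $F$ is nondecreasing and $U=F(w)$, this yields $\|\psi U^p\|_{L^\ell}\leq c\int U^p|D\psi|$ for all $p\geq1$. Moser iteration along $p=1,\ell,\ell^2,\dots$ gives $\sup_{B_r}U\leq c\fint_{B_{2r}}U$. This completes the proof of (\ref{basic}).

By (\ref{basic}) and the Poincar\'e inequality, $w$ has mean oscillation at most $c$ on every ball. The John--Nirenberg inequality provides $\beta_0(n)\in(0,1)$ with $\fint_{B_{2r}}e^{\beta_0w}\fint_{B_{2r}}e^{-\beta_0w}\leq c$, and we may assume that no $\beta_0\ell^i$ equals $1$. Taking $U=e^{\beta_0w}$ above, we find $\fint_{B_{2r}}V^{\beta_0}\leq c\inf_{B_r}V^{\beta_0}$. For $0<\beta<1$, inequality (\ref{cacc}) with $F(w)=U=\min\{V,k\}^\beta$ gives $\int\psi|DU|\leq\frac\beta{1-\beta}\int U|D\psi|$. Hence $\|\psi V^\beta\|_{L^\ell}\leq\frac c{1-\beta}\int V^\beta|D\psi|$. Applying this finitely many times proves the first inequality in (\ref{WH}), with $q$ the first number $\beta_0\ell^i$ that exceeds $1$.

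\textbf{Step C.} By (\ref{flux}),
\begin{equation}\label{band}
-\int\chi_k(w)V\nu\cdot D\psi=\int\psi\chi_k(w)V(\sigma-|Dw|)+\int\psi\chi_k'(w)V|Dw|\geq0.
\end{equation}
Letting $k\to\infty$ shows that $m\geq0$. Finally, $m(B_r)\leq cr^{-1}\int_{B_{2r}}V\leq cr^n\inf_{B_r}V$.
\end{proof}

\begin{lemma}[\textbf{Two-sided potential estimate}]\label{potential}
If $V$ is a supersolution with $\inf_{\R^{n+1}}V=0$, then for all $x\in\R^{n+1}$ and $\rho>0$,
\[
c^{-1}\inf_{B_\rho(x)}V\leq\sup_{r\geq\rho}\frac{m(B_r(x))}{r^n}\leq c\inf_{B_\rho(x)}V.
\]
\end{lemma}

\begin{proof}
The second inequality follows from (\ref{WH}). For the first, center all balls at $x$, and let $\delta=\delta(n)>0$ be a small number to be fixed below. We show that $\inf_{B_\rho}V\leq s$ whenever $s>0$ satisfies $m(B_r)\leq\delta sr^n$ for all $r\geq\rho$. Set
\[
J(r)=\frac1{s\,r^{n+1}}\int_{B_r\cap\{V>s\}}V.
\]
Let $r\geq\rho$, $t\geq s$, and $T=T_{t,\epsilon}(V)$. Choose $\psi\leq1$ supported in $B_r$, with $\psi=1$ on $B_{r/2}$ and $|D\psi|\leq c/r$. Since $DT=-|DT|\nu$, we have $\int\psi V|DT|=\int\psi T\,dm+\int TV\nu\cdot D\psi$, and so
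\[
t\int|D(\psi T)|\leq m(B_r)+2\int TV|D\psi|\leq csr^n(\delta+J(r)).
\]
Applying the Sobolev inequality and letting $\epsilon\to0$, we obtain
\[
|B_{r/2}\cap\{V>t\}|\leq cr^{n+1}(s/t)^\ell(\delta+J(r))^\ell.
\]
Using this at $t=s$ and integrating it over $t>s$ gives $J(r/2)\leq c_0(\delta+J(r))^\ell$, with $c_0=c_0(n)$. Fix $\delta<|B_1|$ with $c_0(2\delta)^\ell\leq\delta$. By (\ref{WH}) and $\inf V=0$, we have $J(2^k\rho)\leq\delta$ for large $k$. Downward induction gives $J(\rho)\leq\delta<|B_1|$, so $V$ cannot exceed $s$ throughout $B_\rho$.
\end{proof}

\subsection{The measure of a soliton}

From now on, $0<\lambda<n$. To a smooth function $u$ on an open subset of $\S^n$ we associate
\[
v=e^{\lambda u},\qquad W=\sqrt{1+|\nabla u|^2},\qquad V(\rho\theta)=\rho^{-\lambda}v(\theta),\qquad V(0)=\infty.
\]
Then $\nu=(\theta-\nabla u)/W$, $|Dw|=\lambda W/\rho$, and $\dv(V\nu)=\rho^{-\lambda-1}\Lop u$, where
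\begin{equation}\label{operator}
\Lop u=-\dv_{\S^n}\frac{v\nabla u}W+(n-\lambda)\frac vW=-v\Big(\dv_{\S^n}\frac{\nabla u}W+\lambda W-\frac nW\Big).
\end{equation}
By (\ref{levelset}) and (\ref{flux}), the radial graph of $e^u$ is a soliton exactly when $\Lop u=0$.

Set $v=\infty$ outside the domain of $u$, and suppose that $V$ is a supersolution. By (\ref{WH}), $m(B_r(0))\leq cr^{n-\lambda}\min v$, so $m$ has no atom at the origin. Testing with products of a function of $\rho$ and a function of $\theta$, we find $dm=\rho^{n-\lambda-1}d\rho\,d\mu(\theta)$, where $\mu$ is the finite positive measure given by
\begin{equation}\label{weak}
\int_{\S^n}\varphi\,d\mu=\int_{\S^n}\frac vW\big(\nabla u\cdot\nabla\varphi+(n-\lambda)\varphi\big)\,d\theta\quad\text{for Lipschitz }\varphi.
\end{equation}
For $\theta\in\S^n$ and $r\leq\frac12$, the number $m(B_r(\theta))$ lies between $c^{-1}r\mu(D_{r/4}(\theta))$ and $cr\mu(D_{4r}(\theta))$. Also, $\sup_{r\geq1/2}r^{-n}m(B_r(\theta))$ is comparable to $\mu(\S^n)$. Shrinking the ball in Lemma~\ref{potential} to its center, we conclude that
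\begin{equation}\label{twosided}
c^{-1}\M\mu\leq v\leq c\,\M\mu\quad\text{on }\S^n,\qquad c=c(n,\lambda).
\end{equation}

\begin{proposition}[\textbf{The area measure is admissible}]\label{measure}
For a properly embedded soliton $\Sigma$ with $0<\lambda<n$, the limit (\ref{area}) exists, and $\mu_\Sigma$ is the measure $\mu$ in (\ref{weak}). It is admissible, and part (3) of Theorem~\ref{main} holds.
\end{proposition}

\begin{proof}
By Proposition~\ref{graph}, $V$ is a supersolution. Let $K=\S^n\setminus\Omega$. Since $\Lop u=0$ on $\Omega$, we have $\supp\mu\subset K$. By (\ref{twosided}), $\mu\neq0$ and $K=\{\M\mu=\infty\}\subset\supp\mu$. So $\mu$ is admissible with support $K$. As $K$ has no interior, it equals $\partial\Omega$, which is the set of asymptotic directions.

It remains to prove (\ref{area}). We have $d\Sigma=e^{nu}W\,d\theta$. For smooth $\varphi$, use in (\ref{weak}) the test function $(R^{n-\lambda}-e^{(n-\lambda)u})_+\,\varphi$, which vanishes near $K$. The result is
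\[
\frac{n-\lambda}{R^{n-\lambda}}\int_{\{e^u<R\}}\varphi\,e^{nu}W=\int_{\{e^u<R\}}\frac vW\Big[\Big(1-\frac{e^{(n-\lambda)u}}{R^{n-\lambda}}\Big)\nabla u\cdot\nabla\varphi+(n-\lambda)\varphi\Big].
\]
Since $v\in L^1(\S^n)$, the right side tends to $\int\varphi\,d\mu$. The case $\varphi=1$ bounds the total masses, so the convergence extends to continuous $\varphi$.
\end{proof}

\section{Construction of expanders}

\begin{lemma}[\textbf{Interior gradient estimate}]\label{gradient}
Let $w$ be smooth on $\overline{B_r(x_0)}$ with $Dw\neq0$. Suppose that $\sigma=|Dw|+\xi$, where $\xi\geq0$ and $|D\xi|\leq\Lambda(1+|Dw|)$. Then $|Dw(x_0)|\leq c(n,r,\Lambda)$.
\end{lemma}

\begin{proof}
Put $P=|Dw|$ and $\eta=r^2-|x-x_0|^2$. Let $\triangle$ and $A$ denote the Laplacian and the second fundamental form of the level sets. These move with normal speed $1/P$, so the variation formula for the mean curvature gives $\partial_\nu\sigma=-P\triangle(1/P)-|A|^2$. At a maximum point of $\eta P$, we have
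\[
\partial_\nu P=-\frac{P\,\partial_\nu\eta}\eta,\qquad P\triangle\frac1P\geq\frac{\triangle\eta}\eta=-\frac{2n+\sigma\,\partial_\nu\eta}\eta.
\]
Since $P\leq\sigma$, it follows that $\sigma^2/n\leq|A|^2\leq(2n+4r\sigma)/\eta+\Lambda(1+\sigma)$ there. This bounds $\eta\sigma$ at that point, and hence bounds $\max\eta P$.
\end{proof}

\begin{theorem}[\textbf{Expanders with prescribed measure}]\label{existence}
For every $0<\lambda<n$ and every admissible $\mu$, there is a properly embedded soliton $\Sigma$ with $\mu_\Sigma=\mu$.
\end{theorem}

\begin{proof}
\textbf{Step A.} We first solve $\Lop u=h$ on $\S^n$ for smooth $h>0$. By (\ref{operator}), the equation is
\begin{equation}\label{approx}
\dv_{\S^n}\frac{\nabla u}W+\lambda W-\frac nW+he^{-\lambda u}=0.
\end{equation}
We use the continuity method along the segment from the constant $n-\lambda$, for which $u=0$ is a solution, to $h$. The linearization has zeroth order coefficient $-\lambda he^{-\lambda u}<0$, so it is invertible. The maximum principle gives $\min h\leq(n-\lambda)e^{\lambda u}\leq\max h$. Lemma~\ref{gradient}, with $\xi=\rho^{-1}he^{-\lambda u}$, then bounds $\nabla u$. The H\"older gradient estimate and the Schauder estimates \cite[Chapters 13 and 6]{GT} bound all higher derivatives. So a smooth solution exists.

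\textbf{Step B.} Let $K=\supp\mu$ and $\Omega=\S^n\setminus K$. Let $h_j$ be the sum of $1/j$ and a mollification of $\mu$ at scale $1/j$, and solve $\Lop u_j=h_j$. The associated functions $V_j$ are supersolutions with $S=\{0\}$. By (\ref{twosided}), $v_j$ is uniformly comparable to $\M(h_j\,d\theta)$. Hence the $u_j$ are uniformly bounded below on $\S^n$, and uniformly bounded above on compact subsets of $\Omega$. On any such subset, $h_j=1/j$ for large $j$. By Lemma~\ref{gradient} and interior regularity, a subsequence converges in $C^\infty_\loc(\Omega)$ to a solution $u$ of $\Lop u=0$.

Since $\mu(D_r)\leq\liminf_j\int_{D_r}h_j$ for open disks, we have $v\geq c^{-1}\M\mu$ on $\Omega$. The function $\M\mu$ is lower semicontinuous and is infinite on $K$. Therefore $u\to\infty$ at $K$, and the radial graph of $e^u$ over the connected set $\Omega$ is a properly embedded soliton $\Sigma$. By (\ref{WH}), the $v_j$ are bounded in $L^q(\S^n)$ with $q>1$. As $K$ has measure zero, we can pass to the limit in (\ref{weak}), which gives $\mu_\Sigma=\mu$.
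\end{proof}

\section{Rigidity of expanders}

\begin{theorem}[\textbf{The measure determines the soliton}]\label{uniqueness}
Let $\Sigma_1,\Sigma_2$ be properly embedded solitons with the same $\lambda\in(0,n)$, with graph functions $u_1,u_2$ and measures $\mu_1,\mu_2$. If $\mu_1=\mu_2$ in a neighborhood of a point $\theta_0\in\supp\mu_1$, then $u_1(\theta)-u_2(\theta)\to0$ as $\theta\to\theta_0$. If $\mu_1=\mu_2$ on $\S^n$, then $\Sigma_1=\Sigma_2$.
\end{theorem}

The proof occupies this section and has three parts. The first develops tools for a blow-up argument. The second uses them to extend a Kato type inequality across the singular set. The third turns that inequality into a pointwise bound.

\subsubsection*{{\bf Part 1:} Limits of supersolutions}

The gradients of a sequence of supersolutions may concentrate. Nevertheless, the limit is a Sobolev function. We prove this with a Jacobian bound of the kind used by Heintze and Karcher \cite{HK}. The truncation in Step C below is a device of Boccardo and Murat \cite{BM}.

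\begin{lemma}[\textbf{Compactness}]\label{compactness}
Let $V_j=e^{-w_j}$ be supersolutions with $\inf_{B_1(0)}V_j$ bounded between two positive constants. Along a subsequence, $w_j\to w$ and $V_j\to V=e^{-w}$, almost everywhere and in $L^1_\loc$. Moreover:
\begin{enumerate}
\item $w$ is locally bounded above, and $\sup_{r>0}\fint_{B_r(x)}V\leq cV(x)$ for almost every $x$.
\item $w\in W^{1,1}_\loc(\R^{n+1})$.
\item Suppose that $\eta_j$ are vector fields with $|\eta_j|\leq1$, converging weakly$^*$ to $\eta$, such that $\dv\eta_j$ is bounded in $L^1_\loc$ and $|Dw_j|-\eta_j\cdot Dw_j\to0$ in $L^1_\loc$. Then $\eta\cdot Dw=|Dw|$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step A.} For any two balls $B\subset B'$, (\ref{WH}) gives $\inf_BV_j\leq c\frac{|B'|}{|B|}\inf_{B'}V_j$. So, on each fixed ball, $\sup w_j$ is a bounded sequence and $V_j$ is bounded in $L^q$. Together with (\ref{basic}), this bounds $w_j$ in $W^{1,1}_\loc$. The convergence follows, and (1) is inherited from (\ref{WH}).

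\textbf{Step B.} For $r\in\{1,\frac12,\frac13,\dots\}$, let $w_j^r(x)=\max_{\overline{B_r(x)}}w_j$. This function is finite and locally Lipschitz, because locally we may replace $w_j$ in its definition by $\max\{w_j,-k\}$ with $k$ large. Suppose that $w_j^r$ is differentiable at $x$ and that the maximum is attained at $y$. Then $w_j^r(x')\geq w_j(y+x'-x)$, with equality at $x'=x$. Hence $Dw_j^r(x)=Dw_j(y)$, and $|Dw_j^r|\leq n/r$ by (\ref{contact}). Passing to a subsequence, we may assume that $w_j^r\to w^r$ locally uniformly for each $r$.

By (\ref{contact}), $x=\Phi(y)$, where $\Phi=\mathrm{id}-r\nu_j$. At such points $y$, the inequality of arithmetic and geometric means gives
\[
0\leq\det D\Phi=\prod_{i=1}^n(1-r\kappa_i)\leq\Big(1-\frac{r\sigma_j}n\Big)^n\leq1.
\]
Fix a ball $B_R$. By the area formula, for every $\Lambda>0$,
\begin{equation}\label{ABP}
\int_{B_R}(|Dw_j^r|-\Lambda)_+\leq\omega_j\big([\Lambda,n/r]\big),\quad\text{where}\quad\omega_j(I)=\int_{B_{R+1}\cap\{|Dw_j|\in I\}}|Dw_j|.
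\end{equation}
The measures $\omega_j$ on $[0,\infty)$ have bounded mass by (\ref{basic}). So a subsequence converges, against compactly supported continuous functions, to a finite measure $\omega$. The interval in (\ref{ABP}) is compact or empty, and the left side is a convex functional of $Dw_j^r$. Therefore
\[
\int_{B_R}(|Dw^r|-\Lambda)_+\leq\omega([\Lambda,\infty))\quad\text{for all }r\text{ and }\Lambda.
\]
The right side tends to $0$ as $\Lambda\to\infty$, so the family $\{Dw^r\}$ is uniformly integrable on $B_R$.

By (\ref{basic}), $w^r(x)\leq t+c\fint_{B_{2r}(x)}(w-t)_+$ for every $t$, while $w^r\geq w$ almost everywhere. Taking $t=w(x)$ at Lebesgue points shows that $w^r$ decreases to $w$ almost everywhere as $r\to0$. The Dunford--Pettis theorem now gives (2).

\textbf{Step C.} Fix $\psi$, a number $\delta>0$, and a smooth function $\varphi$. Let $[s]_\delta=\max\{-\delta,\min\{s,\delta\}\}$ and $\tilde w_j=\varphi+[w_j-\varphi]_\delta$. Then
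\[
|D\tilde w_j|\leq\eta_j\cdot D\tilde w_j+(|Dw_j|-\eta_j\cdot Dw_j)+2|D\varphi|\,\mathbf 1_{\{|w_j-\varphi|\geq\delta\}}.
\]
Integration by parts gives $|\int\psi\,\eta_j\cdot D(\tilde w_j-\varphi)|\leq c\delta$, with $c$ independent of $j$, $\delta$, and $\varphi$. By lower semicontinuity of the total variation,
\[
\int\psi\,\big|D(\varphi+[w-\varphi]_\delta)\big|\leq\int\psi\,\eta\cdot D\varphi+c\delta+2\int_{\{|w-\varphi|\geq\delta\}}\psi|D\varphi|.
\]
By (2), we may let $\varphi\to w$ in $W^{1,1}_\loc$, and then $\delta\to0$. We get $\int\psi|Dw|\leq\int\psi\,\eta\cdot Dw$, which proves (3) because $|\eta|\leq1$.
\end{proof}

When $\dv Z$ is a signed Radon measure, we write $\dv^aZ$ for the density of its absolutely continuous part and $\dv^sZ$ for its singular part. The next lemma is a variant of the product rule for divergence-measure fields \cite{CF}.

\begin{lemma}[\textbf{Product rule}]\label{product}
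Let $V$ be either a limit as in Lemma~\ref{compactness} or the constant $1$. Suppose that $|Z|\leq cV$, that $\dv Z$ is a Radon measure, and that $\varphi\in W^{1,1}_\loc\cap L^\infty_\loc$ satisfies $V|D\varphi|\in L^1_\loc$. Then $\dv(\varphi Z)$ is a Radon measure and
\[
\dv^a(\varphi Z)=\varphi\dv^aZ+Z\cdot D\varphi.
\]
If $|\varphi|\leq1$, then also $|\dv^s(\varphi Z)|\leq|\dv^sZ|$.
\end{lemma}

\begin{proof}
Denoting mollification by a subscript $\epsilon$, we have
\[
\dv(\varphi Z_\epsilon)=\varphi\,(\dv^aZ)_\epsilon+Z_\epsilon\cdot D\varphi+\varphi\,(\dv^sZ)_\epsilon.
\]
By Lemma~\ref{compactness}(1), $|Z_\epsilon|\leq cV$, so the first two terms converge in $L^1_\loc$. On any ball, each weak limit of the third term is bounded by $\sup|\varphi|$ times $|\dv^sZ|$, and hence is singular.
\end{proof}

\begin{lemma}[\textbf{Locality of the mean curvature}]\label{locality}
Let $w\in W^{1,1}_\loc(\R^{n+1})$. For $i=1,2$, let $\eta_i$ be a vector field such that $|\eta_i|\leq1$, $\dv\eta_i$ is a Radon measure, and $\eta_i\cdot Dw=|Dw|$. Then $\dv^a\eta_1=\dv^a\eta_2$ almost everywhere on $\{Dw\neq0\}$.
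\end{lemma}

\begin{proof}
Fix a unit vector $e$. For $\tau>0$, let a superscript $\tau$ denote composition with $x\mapsto x+\tau e$. Put $g(s)=\min\{s_+,1\}$ and $\varphi_\tau=g((w^\tau-w)/\tau)$. The hypotheses give $(\eta_2^\tau-\eta_1)\cdot(Dw^\tau-Dw)\geq0$, and therefore $(\eta_2^\tau-\eta_1)\cdot D\varphi_\tau\geq0$. By Lemma~\ref{product},
\[
\int\psi\varphi_\tau(\dv^a\eta_2^\tau-\dv^a\eta_1)\leq-\int\varphi_\tau(\eta_2^\tau-\eta_1)\cdot D\psi+\int\psi\,d\big(|\dv^s\eta_2^\tau|+|\dv^s\eta_1|\big).
\]
As $\tau\to0$, the bounded functions $\varphi_\tau$ converge to $g(\partial_ew)$ in $L^1_\loc$. Since $\eta_1=\eta_2$ wherever $Dw\neq0$, the first term on the right tends to $0$. Thus the measure $g(\partial_ew)(\dv^a\eta_2-\dv^a\eta_1)\,dx$ is bounded above by a singular measure, so it is nonpositive. To finish, let $e$ run through the coordinate vectors and their negatives, and exchange $\eta_1$ and $\eta_2$.
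\end{proof}

\subsubsection*{{\bf Part 2:} A Kato inequality across the singular set}

Assume that $\mu_1=\mu_2$ near $\theta_0\in\supp\mu_1$, and let $V_i,w_i,\nu_i,m_i$ be associated with $\Sigma_i$. Near $\theta_0$ we have $\M\mu_1\leq\M\mu_2+c$ and $\M\mu_2\leq\M\mu_1+c$, and both maximal functions have positive lower bounds. By (\ref{twosided}), there is a ball $B=B_{2r_0}(\theta_0)$, away from the origin, with the following properties. In $B$, the two singular sets are the same set $S$, the measures $m_1$ and $m_2$ are the same measure $m$, concentrated on $S$, and
\[
f=w_2-w_1=\log(V_1/V_2)
\]
is bounded on $B\setminus S$.

\begin{lemma}[\textbf{Kato inequality}]\label{kato}
For every $a>0$, we have $\dv\big(\mathbf 1_{\{f>a\}}(V_1\nu_1-e^aV_2\nu_2)\big)\leq0$ as distributions in $B$.
\end{lemma}

\begin{proof}
Given a smooth function $\alpha'\geq0$ with compact support in $\R$, set
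\[
\alpha(t)=\int_{-\infty}^t\alpha'(s)\,ds,\qquad\beta(t)=\int_{-\infty}^te^s\alpha'(s)\,ds,\qquad Y=\alpha(f)V_1\nu_1-\beta(f)V_2\nu_2.
\]
We will prove that $\dv Y\leq0$ when $\alpha'$ is supported in $(0,\infty)$. The lemma then follows by taking $\alpha'$ with integral $1$ and support in $(a,a+\epsilon)$, and letting $\epsilon\to0$.

\textbf{Step A.} We find the form of $\dv Y$ for general $\alpha$. Outside $S$, the fields $V_i\nu_i$ are divergence free, so
\[
\dv Y=\alpha'(f)V_1(\nu_1-\nu_2)\cdot Df=-\alpha'(f)E,\qquad E:=V_1(|Dw_1|+|Dw_2|)(1-\nu_1\cdot\nu_2)\geq0.
\]
Hence, for $\psi$ supported in $B$,
\[
-\int\chi_k(w_1)Y\cdot D\psi+\int\psi\chi_k(w_1)\alpha'(f)E=\int\psi\chi_k'(w_1)\,Y\cdot Dw_1.
\]
Since $|Y|\leq cV_1$, the right side is at most $c\int\psi\chi_k'(w_1)V_1|Dw_1|$ in absolute value. By (\ref{band}) and (\ref{levelset}), this bound tends to $c\int\psi\,dm$. So $\alpha'(f)E\in L^1_\loc(B)$ by monotone convergence, and
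\begin{equation}\label{divY}
\dv Y=-\alpha'(f)E\,dx+\gamma\,m\quad\text{for some }\gamma\in L^\infty(m).
\end{equation}
Choosing $\alpha'=1$ on the range of $f$ shows that $E\in L^1_\loc(B)$. From now on, $\alpha'$ is supported in $(0,\infty)$, so that $\alpha\leq\beta$. We must show that $\gamma\leq0$ almost everywhere with respect to $m$.

\textbf{Step B.} We blow up. The measures $E\,dx$ and $m$ are mutually singular. By the Besicovitch differentiation theorem, $m$-almost every $x_0\in S\cap B$ satisfies
\begin{equation}\label{lebesgue}
\int_{B_r(x_0)}E\,dx+\int_{B_r(x_0)}|\gamma-\gamma(x_0)|\,dm=o\big(m(B_r(x_0))\big)\quad\text{as }r\to0.
\end{equation}
Fix such a point and put $\Theta(r)=r^{-n}m_1(B_r(x_0))$. By Lemma~\ref{potential}, $\sup_{r\geq\rho}\Theta(r)$ is finite for each $\rho>0$ and tends to $\infty$ as $\rho\to0$. So there are radii $r_j\to0$ with $\Theta(r)\leq2\Theta(r_j)$ for all $r\geq r_j$. Consider the supersolutions
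\[
V_{i,j}(x)=V_i(x_0+r_jx)/\Theta(r_j),\qquad i=1,2.
\]
They satisfy the hypothesis of Lemma~\ref{compactness}, by Lemma~\ref{potential} and the boundedness of $f$. For fixed $R\geq1$ and large $j$, they have the same measure $m^j$ on $B_R(0)$, with $m^j(B_1(0))=1$ and $m^j(B_R(0))\leq2R^n$. Since the $V_{1,j}$ are locally uniformly bounded below, (\ref{lebesgue}) gives
\begin{equation}\label{angle}
(|Dw_{1,j}|+|Dw_{2,j}|)(1-\nu_{1,j}\cdot\nu_{2,j})\to0\quad\text{in }L^1_\loc.
\end{equation}

Pass to a subsequence along which $V_{i,j}$ converges as in Lemma~\ref{compactness}, $\nu_{i,j}$ converges weakly$^*$, and $m^j$ converges weakly. \emph{For the rest of this proof, $V_i,w_i,\nu_i,m$ denote the limits, and $f$ and $Y$ are formed from them.} Then $m\neq0$, the function $f$ is bounded and lies in $W^{1,1}_\loc$, and $\dv\nu_i$ is a positive measure. By (\ref{divY}) and (\ref{lebesgue}),
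\begin{equation}\label{limit}
\dv(V_1\nu_1)=\dv(V_2\nu_2)=m,\qquad\dv Y=\gamma(x_0)\,m\quad\text{on }\R^{n+1}.
\end{equation}
By (\ref{basic}), (\ref{angle}), and Lemma~\ref{compactness}(3),
\begin{equation}\label{calibration}
\nu_k\cdot Dw_i=|Dw_i|\quad\text{for all }i,k\in\{1,2\}.
\end{equation}

\textbf{Step C.} We compare absolutely continuous parts. Let $m^a$ be the density of the absolutely continuous part of $m$. Lemma~\ref{product}, with $\varphi=1/V_i=e^{w_i}$, turns (\ref{limit}) into
\begin{equation}\label{ac}
\dv^a\nu_i=|Dw_i|+\frac{m^a}{V_i},\qquad\dv^a\frac Y{V_1}=\frac Y{V_1}\cdot Dw_1+\gamma(x_0)\frac{m^a}{V_1}.
\end{equation}
On the other hand, $Y/V_1=\alpha\nu_1-\beta e^{-f}\nu_2$, where $\alpha$ and $\beta$ are evaluated at $f$. By Lemma~\ref{product} for bounded fields, (\ref{calibration}), and the first identity in (\ref{ac}),
\begin{align*}
\dv^a\frac Y{V_1}&=\alpha\dv^a\nu_1-\beta e^{-f}\dv^a\nu_2+\alpha'\,(\nu_1-\nu_2)\cdot Df+\beta e^{-f}\nu_2\cdot Df\\
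&=\alpha\Big(|Dw_1|+\frac{m^a}{V_1}\Big)-\beta e^{-f}\Big(|Dw_2|+\frac{m^a}{V_2}\Big)+\beta e^{-f}\big(|Dw_2|-|Dw_1|\big)\\
&=\frac Y{V_1}\cdot Dw_1+(\alpha-\beta)\frac{m^a}{V_1}.
\end{align*}
Hence $\gamma(x_0)m^a=(\alpha-\beta)m^a\leq0$. If $m^a$ is not almost everywhere zero, then $\gamma(x_0)\leq0$.

Suppose instead that $m^a=0$. Then $\dv^a\nu_i=|Dw_i|$ by (\ref{ac}). Applying Lemma~\ref{locality} with $w=w_1$ and with $w=w_2$ gives $|Dw_1|=|Dw_2|$ almost everywhere. By (\ref{calibration}), $Dw_i=|Dw_i|\nu_1$, so $Df=0$ almost everywhere. Since $f\in W^{1,1}_\loc$, it is constant. Then (\ref{limit}) gives $\gamma(x_0)m=(\alpha(f)-\beta(f))m$. As $m\neq0$, we again have $\gamma(x_0)\leq0$.
\end{proof}

\subsubsection*{{\bf Part 3:} From the Kato inequality to uniqueness}

\begin{proof}[Proof of Theorem~\ref{uniqueness}]
We use a De Giorgi iteration for the original, unscaled functions. All balls are centered at $\theta_0$.

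\textbf{Step A.} Let $0<2\delta\leq a\leq1$ and $t>0$. Write $T=T_{t,\epsilon}$, and let $\psi$ be supported in $B$. Testing Lemma~\ref{kato} at the level $a-\delta$ with $\psi T(V_1)$ gives
\[
\int_{\{f>a-\delta\}}\psi\,(V_1-e^{a-\delta}V_2)\,|DT(V_1)|\leq2I,\qquad I:=\int_{\{f>a-\delta,\ V_1>t\}}V_1|D\psi|.
\]
On $\{f>a\}$ we have $V_1-e^{a-\delta}V_2\geq\delta V_1/2$. Therefore $\int_{\{f>a\}}\psi|DT(V_1)|\leq4I/(\delta t)$.

The function $\varphi=(T(V_1)-T(e^aV_2))_+$ is locally Lipschitz, and $\{\varphi>0\}\subset\{f>a,\ V_1>t\}$. Testing $\dv\nu_2\geq0$ with $\psi\varphi$ gives
\[
\int_{\{\varphi>0\}}\psi|DT(e^aV_2)|\leq\int_{\{\varphi>0\}}\psi|DT(V_1)|+\int\varphi|D\psi|.
\]
Since $\int\varphi|D\psi|\leq I/t$, we obtain $\int|D(\psi\varphi)|\leq cI/(\delta t)$. Applying the Sobolev inequality and letting $\epsilon\to0$, we arrive at
\begin{equation}\label{gap}
\big|\{\psi=1\}\cap\{e^aV_2\leq t<V_1\}\big|\leq c\Big(\frac I{\delta t}\Big)^\ell.
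\end{equation}

\textbf{Step B.} For $s\geq1$, define
\[
Q(a,r)=\int_{B_r}\big(V_1-e^a\max\{V_2,s\}\big)_+=\int_{e^as}^\infty\big|B_r\cap\{e^aV_2\leq t<V_1\}\big|\,dt.
\]
Let $r<r'\leq2r_0$, and choose $\psi$ supported in $B_{r'}$, with $\psi=1$ on $B_r$ and $|D\psi|\leq c/(r'-r)$. If $t\geq e^as$, then $V_1>e^{a-\delta}\max\{V_2,s\}$ on the domain of integration of $I$. So $V_1\leq\frac2\delta(V_1-e^{a-2\delta}\max\{V_2,s\})$ there. Integrating (\ref{gap}) in $t$ yields
\[
Q(a,r)\leq c(n)\Big(\frac{Q(a-2\delta,r')}{\delta^2(r'-r)}\Big)^\ell.
\]
Fix $b\in(0,1)$ and set $Q_k=Q\big(b(1-2^{-k}),\,r_0(1+2^{-k})\big)$. Then $Q_{k+1}\leq c(n,b,r_0)\,(8^kQ_k)^\ell$. Since $\ell>1$, this forces $Q_k\to0$ as soon as $Q_0$ lies below a positive threshold depending only on $n$, $b$, and $r_0$. But $Q_0\leq\int_B(V_1-s)_+$, which tends to $0$ as $s\to\infty$. So $Q(b,r_0)=0$ for some $s$, that is,
\[
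V_1\leq e^b\max\{V_2,s\}\quad\text{in }B_{r_0}.
\]
Near $\theta_0$ we have $V_2>s$, and hence $\lambda(u_1-u_2)=f\leq b$. As $b$ is arbitrary and the two solitons play symmetric roles, $u_1-u_2\to0$ at $\theta_0$.

\textbf{Step C.} If $\mu_1=\mu_2$ on $\S^n$, then $u_1$ and $u_2$ have the same connected domain $\Omega$, and $u_1-u_2\to0$ at each point of $\partial\Omega\neq\emptyset$. Both functions solve (\ref{approx}) with $h=0$, an equation that involves only derivatives of $u$. So $u_1-u_2$ solves a linear elliptic equation with no zeroth order term, and the strong maximum principle gives $u_1=u_2$.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Bottles with many necks and other examples}

In this section, all solitons are properly embedded and have a fixed constant $C>1/n$, unless stated otherwise. By Theorem~\ref{main}, an orthogonal transformation preserves $\Sigma$ if and only if it preserves $\mu_\Sigma$. In particular, a soliton whose asymptotic directions lie in $\{\theta_0,-\theta_0\}$ is rotationally symmetric about $\R\theta_0$. For embedded solitons, this gives the conclusion of \cite{DFL} for every $C>1/n$, with no assumption on the shape of the ends.

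\subsection{Solitons with finitely many ends}

Every nonzero measure with finite support is admissible, because $n\geq2$. The weights of such a measure have the following meaning.

\begin{lemma}[\textbf{Shape of an isolated end}]\label{end}
Let $\theta_0$ be an isolated point of $\supp\mu_\Sigma$, with mass $a$. Then, as $X/|X|\to\theta_0$ on $\Sigma$,
\[
\operatorname{dist}(X,\R\theta_0)^{n-1}\,|X|^{\lambda-n+1}\longrightarrow\frac a{|\S^{n-1}|}.
\]
\end{lemma}

\begin{proof}
By the local statement in Theorem~\ref{uniqueness}, we may assume that $\mu_\Sigma=a\delta_{\theta_0}$. Then $u$ depends only on the distance $d$ from $\theta_0$, and we must show that $y(d)=|\S^{n-1}|d^{n-1}v(d)/a$ tends to $1$ as $d\to0$. Letting $\varphi$ in (\ref{weak}) approach the indicator function of $D_d(\theta_0)$, we get
\[
a=-|\S^{n-1}|\,(\sin d)^{n-1}\,\frac{vu'}W+(n-\lambda)\int_{D_d(\theta_0)}\frac vW.
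\]
Hence $-yu'/W\to1$, and in particular $\liminf y\geq1$. Fix $\epsilon>0$. At small $d$ where $y\geq1+\epsilon$, the quotient $|u'|/W$ stays away from $1$, so $|u'|\leq c(\epsilon)$. Thus there is $d_1>0$ such that $(\log y)'=\frac{n-1}d+\lambda u'\geq\frac1{2d}$ whenever $d\leq d_1$ and $y(d)\geq1+\epsilon$. For any such $d$, the function $y$ increases on $[d,d_1]$, and $y(d_1)\geq(d_1/d)^{1/2}$. This is impossible for small $d$, so $\limsup y\leq1+\epsilon$.
\end{proof}

\begin{theorem}[\textbf{Bottles with many necks}]\label{bottles}
Let $C=\frac1{n-1}$ and $k\geq1$. Given distinct points $\theta_1,\dots,\theta_k\in\S^n$ and radii $R_1,\dots,R_k>0$, there is exactly one soliton whose asymptotic directions are $\theta_1,\dots,\theta_k$ and on which $\operatorname{dist}(X,\R\theta_i)\to R_i$ as $X/|X|\to\theta_i$. It is diffeomorphic to $\S^n$ with $k$ points removed.
\end{theorem}

\begin{proof}
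Here $\lambda=n-1$. By Lemma~\ref{end}, the conditions hold if and only if $\mu_\Sigma=|\S^{n-1}|\sum_iR_i^{n-1}\delta_{\theta_i}$. Now apply Theorem~\ref{main}.
\end{proof}

The infinite bottles of \cite{DLW} are the case $k=2$, $\theta_2=-\theta_1$, $R_1\neq R_2$. The case $k=1$ is an example of Huisken and Ilmanen \cite{HI1997}.

\begin{corollary}[\textbf{Solitons in $\R^3$}]\label{R3}
Let $n=2$ and $C>1/2$. Every soliton has genus zero. The solitons with exactly $k<\infty$ ends correspond bijectively to the sets of $k$ distinct points of $\S^2$ with positive weights. In particular, up to rotations and dilations there is exactly one soliton with one end, and it is rotationally symmetric.
\end{corollary}

\begin{proof}
The soliton is diffeomorphic to $\S^2\setminus K$, where $K=\supp\mu_\Sigma$. Since $\Hm^1(K)=0$, the set $K$ is totally disconnected, so its points correspond to the ends. The claims follow from Theorem~\ref{main} and the scaling law $\mu_{t\Sigma}=t^\lambda\mu_\Sigma$.
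\end{proof}

\subsection{Solitons with infinitely many asymptotic directions}

\begin{corollary}[\textbf{Sets of asymptotic directions}]\label{directions}
A subset $K\subset\S^n$ is the set of asymptotic directions of a soliton if and only if it is nonempty and compact with $\Hm^{n-1}(K)=0$.
\end{corollary}

\begin{proof}
Only the construction of an admissible measure with support $K$ remains. For each $j\geq1$, cover $K$ by finitely many disks $D_{r_{ij}}(\theta_{ij})$ with $\theta_{ij}\in K$ and $\sum_ir_{ij}^{n-1}<4^{-j}$. The measure $\mu=\sum_{i,j}2^jr_{ij}^{n-1}\delta_{\theta_{ij}}$ is finite and is supported in $K$. It satisfies $\M\mu\geq2^j$ on $K$ for every $j$. So it is admissible, and its support is $K$.
\end{proof}

\begin{example}[\textbf{Cantor sets and arcs}]
A Cantor set of zero length in $\S^2$ gives expanders in $\R^3$ with uncountably many ends. For $n\geq3$, the length measure of a smooth embedded compact arc in $\S^n$ is admissible, and the corresponding expander is diffeomorphic to $\R^n$. If no nontrivial orthogonal transformation preserves the arc, then none preserves the expander. So the rigidity of one-ended solitons in Corollary~\ref{R3} fails in every higher dimension.
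\end{example}

\begin{remark}
Embeddedness cannot be dropped from Theorem~\ref{main}. For $C>1$, the planar soliton whose support function is $\cosh(\sqrt{C-1}\,t)$, with $t\in\R$ the tangential angle, is properly immersed and winds infinitely often around the origin (see Section 3 of the first arXiv version of \cite{DLW}). Its product with $\R^{n-1}$ is a properly immersed soliton that is not a radial graph. We make no claim about embedded solitons that are complete but not proper.
\end{remark}

\end{document}
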